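\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Vt}{\widetilde V}
\newcommand{\Yt}{\widetilde Y}
\newcommand{\Ob}{\overline\Omega}

\title{Projective structures on exotic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use Benoist's theory of bricks to study which smooth manifolds homotopy equivalent to $\T^d$ carry a projective or affine structure. A structure of rank $r$ forces the manifold to be diffeomorphic to a product $Y\times\T^r$, and for $r>d/2$ this condition is also sufficient. We show that the rank is at least $(1-o(1))\log_2 d$, and at least $\sqrt d-\frac32$ when the holonomy is diagonal. As a consequence, in every dimension $d\ge12$ there is a closed affine manifold homeomorphic but not diffeomorphic to $\T^d$, while the connected sum of $\T^d$ with an exotic sphere has no projective structure. We also answer a question of Benoist on products $M\times\T^k$, with upper and lower bounds on $k$.
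\end{abstract}

\section{Introduction}

A projective structure on a $d$-manifold is an atlas with values in $\Sph^d$ and coordinate changes in $\SL^\pm(d+1,\R)$. An affine structure is an atlas with values in $\R^d$ and affine coordinate changes; see \cite{Gol22}. On $\T^2$ the affine structures were determined in \cite{NY74,FA75} and the projective ones in \cite{Gol77}. Smillie \cite{Smi77} studied affine manifolds with diagonal holonomy.

Benoist \cite{Ben94,Ben00} showed that a closed projective manifold with nilpotent holonomy is assembled from finitely many \emph{bricks}, cut out by the orbits of a nilpotent group $N$. The least dimension of an orbit that occurs is the \emph{rank}. Choi \cite{Cho} completed Benoist's treatment of cyclic holonomy, and Leitner and Riestenberg \cite{LR26} recently classified structures of rank $3$ and $4$ on $\T^4$.

Benoist's theory applies equally to a \emph{homotopy torus}, a closed smooth manifold homotopy equivalent to $\T^d$. Such a manifold is homeomorphic to $\T^d$, but for $d\ge5$ it need not be diffeomorphic to it \cite{HS70,Wal69,HW69}; see also \cite{BKKT}. A homotopy torus with a complete affine structure is standard \cite{FGH81}, which extends Bieberbach's theorem. We ask what remains of this rigidity without completeness. Throughout, rank is taken with respect to a group $N$ without elliptic elements, as in \cite{LR26}.

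\subsection*{Large rank}

\begin{theorem}\label{thm:main}
Let $V$ be a homotopy torus of dimension $d$.
\begin{enumerate}
\item If $V$ carries a projective structure of rank $r$, then $V$ is diffeomorphic to $Y\times\T^r$ for some homotopy torus $Y$.
\item Conversely, if $V$ is diffeomorphic to $Y\times\T^r$ and $2r\ge d+1$, then $V$ carries a projective structure of rank $r$ with diagonal holonomy. If $2r\ge d+2$, this structure can be chosen affine.
\end{enumerate}
\end{theorem}

\subsection*{Small rank}

The rank cannot stay bounded as the dimension grows. We prove this for a class of manifolds containing all homotopy tori.

\begin{theorem}\label{thm:rank}
Let $V$ be a closed aspherical $d$-manifold with $\pi_1V=P\times\Z^k$, where $P$ has trivial center. Suppose that $V$ carries a projective structure of rank $r$ with abelian holonomy. Then
\[ d-r<2^{r+1}(r+1)\log(2d+2). \]
If the holonomy is diagonal and $N$ is the diagonal group, then
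\[ d-r\le(r+1)^2. \]
\end{theorem}

These two theorems have the following consequences. No assumption is made on the holonomy in (2).

\begin{corollary}\label{cor:exotic}
\begin{enumerate}
\item For every $d\ge12$ there is a closed affine manifold homeomorphic but not diffeomorphic to $\T^d$.
\item A homotopy $d$-torus with a projective structure is diffeomorphic to $Y\times\T^r$ with $r\ge(1-o(1))\log_2d$. If $\Sigma$ is an exotic sphere of dimension $d\ge7$, then $\T^d\#\Sigma$ has no projective structure, although $(\T^d\#\Sigma)\times\T^{d+1}$ has one.
\item No algorithm decides whether a closed affine $12$-manifold with diagonal holonomy, given by a finite rational atlas, is diffeomorphic to $\T^{12}$.
\end{enumerate}
\end{corollary}

We know of no earlier example of an affine or projective structure on an exotic torus. Part (3) shows that there is no algorithm, valid in all dimensions, for deciding which gluings of bricks are tori.

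\subsection*{Products with tori}

Benoist asked whether every closed manifold $M$ acquires an affine or projective structure with diagonal holonomy after multiplication by some torus (\cite{Ben00}; see \cite[Section 1]{Cho}). Our methods answer this and bound the number of circles needed.

\begin{theorem}\label{thm:products}
Let $M$ be a closed connected $m$-manifold.
\begin{enumerate}
\item If $TM\oplus\R$ is a sum of line bundles, then $M\times\T^{m+1}$ has a projective structure and $M\times\T^{m+2}$ has an affine structure, both with diagonal holonomy.
\item Some $M\times\T^k$ has an affine (equivalently, projective) structure with diagonal holonomy if and only if $TM$ is stably a sum of line bundles.
\item If $M$ is a product of closed orientable surfaces of genus at least $2$, then (1) applies, and every $k$ as in (2) satisfies $k\ge\sqrt m-1$.
\end{enumerate}
\end{theorem}

\begin{remark}
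We do not determine the least rank of a projective structure on $\T^d$. In particular, we do not know whether Theorem \ref{thm:main}(2) holds for ranks between the bounds of Theorem \ref{thm:rank} and $d/2$.
\end{remark}

\subsection*{Organization}

Section \ref{sec:prelim} recalls the theory of bricks and proves the splitting in Theorem \ref{thm:main}(1). Section \ref{sec:construct} builds structures from hypersurfaces transverse to a periodic flow on $\R^{m+1}$. Section \ref{sec:lower} proves Theorem \ref{thm:rank}. Section \ref{sec:tori} applies these results to homotopy tori.

\section{Preliminaries}\label{sec:prelim}

\subsection{Generalities}

Manifolds are smooth and connected. A projective structure on $V$, with deck group $\Gamma$, is given by a local diffeomorphism $D\colon\Vt\to\Sph^d$, equivariant under a homomorphism $h\colon\Gamma\to\SL^\pm(d+1,\R)$. The holonomy is \emph{diagonal} if $h(\Gamma)$ consists of real diagonal matrices. We regard affine structures as projective ones through $x\mapsto[x:1]$.

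Let $Y$ be a closed aspherical manifold. An open set $U\subset Y$ is \emph{small} if every component of its preimage in $\Yt$ has compact closure. The following form of Lebesgue's covering theorem is standard; compare \cite{Gro83}.

\begin{lemma}\label{lem:lebesgue}
If $Y$ has a finite cover by small open sets, with each point lying in at most $t$ of them, then $\dim Y\le t-1$.
\end{lemma}

\begin{proof}
The components of the preimages form a cover of $\Yt$ whose nerve $K$ has dimension at most $t-1$. Their stabilizers in $\pi_1Y$ are finite, hence trivial, so $\pi_1Y$ acts freely on $K$. A partition of unity gives an equivariant map $\Yt\to K$. Since $\Yt$ is contractible, there is an equivariant map $K\to\Yt$, and the identity of $Y$ factors up to homotopy through $\pi_1Y\backslash K$. Now use that the top homology of $Y$ with $\Z/2$ coefficients is nonzero.
\end{proof}

\subsection{Nilpotent projective manifolds}

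Split $\R^{d+1}$ into $L$ blocks of consecutive coordinates. Let $N\subset\SL(d+1,\R)$ be the group of matrices acting on each block by a positive scalar times an upper triangular unipotent matrix. Up to conjugacy, these are the maximal connected nilpotent subgroups without elliptic elements. When all blocks have size one, $N$ is the \emph{diagonal group}.

The \emph{level} $a_\ell$ of a vector in the $\ell$-th block is the position of its last nonzero coordinate in that block, or $0$ if there is none. When $a_\ell>0$, the \emph{sign} of the block is the sign of that coordinate. The $N$-orbits in $\Sph^d$ are obtained by fixing all levels and signs. They are convex cells of dimension $\sum a_\ell-1$.

Let $V$ be a closed projective manifold with abelian holonomy, such that $\Gamma'=h^{-1}(N)$ has finite index in $\Gamma$.

\begin{theorem}[{Benoist \cite[Section 3]{Ben94}; see \cite[Section 2]{LR26}}]\label{thm:bricks}
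The action of $N$ lifts to $\Vt$. For each open orbit $\Omega\subset\Vt$, the map $D$ is a homeomorphism from $\Ob$ onto its image. The group $\Gamma_0=\{\gamma\in\Gamma':\gamma\Omega=\Omega\}$ is independent of $\Omega$ and acts cocompactly on $\Ob$.
\end{theorem}

Since $D$ is a local diffeomorphism and the orbits in $\Sph^d$ are convex and finite in number, the orbits in $\Vt$ form a locally finite family. Each lies in some $\Ob$.

By Theorem \ref{thm:bricks}, $h$ maps $\Gamma_0$ isomorphically onto a discrete abelian subgroup of $N$. So $\Gamma_0\cong\Z^r$, and $r$ is the \emph{rank} of the structure. The logarithms of the elements of $h(\Gamma_0)$ span an abelian subalgebra $\mathfrak b$, and $h(\Gamma_0)$ is a lattice in $B=\exp\mathfrak b\cong\R^r$. We call an orbit of dimension $r$ in $\Vt$ a \emph{vertex}. The next lemma is largely contained in \cite[Section 2]{LR26}.

\begin{lemma}\label{lem:B}
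\begin{enumerate}
\item $B$ acts freely and properly on $\Vt$ and commutes with $\Gamma$. Each $\gamma\in\Gamma_0$ acts on $\Vt$ as the element $h(\gamma)$ of $B$.
\item The closure $\overline F$ of an orbit $F\subset\Vt$ is compact modulo $B$ and contains a vertex.
\item $D$ maps $\overline F$ homeomorphically onto a relatively open, $N$-invariant subset of $\overline{D(F)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The maps $\gamma$ and $h(\gamma)$ lift the same transformation of $\Sph^d$. They agree on $\Omega$, where $D$ is injective, so they agree everywhere. Hence $B$ acts properly and cocompactly on each $\Ob$, and properly on $\Vt$ by local finiteness. The action is free because $B$ has no nontrivial compact subgroup. Finally, $\log h(\gamma)$ is a polynomial in $h(\gamma)$, so $\mathfrak b$ commutes with $h(\Gamma)$. The corresponding vector fields on $\Vt$ are therefore $\Gamma$-invariant.

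(2) Compactness follows from $\overline F\subset\Ob$. An orbit $E\subset\overline F$ of least dimension is closed. Then $B\backslash E$ is a closed contractible manifold, hence a point.

(3) Only openness needs proof. Let $z\in\overline F$, and choose a neighborhood of $z$ which $D$ maps diffeomorphically onto a convex ball. The intersection of this ball with $D(F)$ is connected, so its preimage in the neighborhood lies in $F$. Take closures.
\end{proof}

\subsection{Splitting off a torus}

\begin{proposition}\label{prop:split}
Let $V$ be as in Theorem \ref{thm:rank}. Then $r\le k$ and $\Gamma=\Gamma_0\times\Lambda$ with $\Lambda\cong P\times\Z^{k-r}$. Moreover $V$ is diffeomorphic to $Y\times\T^r$, where $Y$ is a closed aspherical manifold with universal cover $\Yt=B\backslash\Vt$ and deck group $\Lambda$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:B}(1), $\Gamma_0$ is central, so $\Gamma_0\subset\Z^k$. The torus $B/h(\Gamma_0)$ acts on $V$ with finite stabilizers. We show that it acts freely, by the classical argument of \cite{CR72}.

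Suppose $bx=\gamma x$ with $b\in B$, $\gamma\in\Gamma$ and $x\in\Vt$. Some power $b^j$ with $j\ge1$ lies in $h(\Gamma_0)$, and then $\gamma^j=b^j$ as transformations of $\Vt$. Since $P$ is torsion-free, $\gamma\in\Z^k$. Thus $\gamma^{-1}b$ has finite order and commutes with $\Gamma$.

If $\gamma^{-1}b$ were nontrivial, one of its powers would have prime order $p$. The fixed set $E$ of that power is a proper closed $\Gamma$-invariant submanifold, and it is $\Z/p$-acyclic by Smith theory. So $\Gamma\backslash E$ has dimension less than $d$ and has the same $\Z/p$-cohomology as $\Gamma$, also with twisted coefficients. This contradicts Poincar\'e duality for $V$. Hence $\gamma=b$, so $\gamma$ preserves $\Omega$ and lies in $\Gamma_0$.

It follows that $\Gamma/\Gamma_0$ acts freely and cocompactly on the contractible manifold $\Yt=B\backslash\Vt$. So $\Gamma/\Gamma_0$ is torsion-free, and $\Gamma_0$ is a direct summand of $\Z^k$. This gives $\Lambda$. The principal $B$-bundle $\Lambda\backslash\Vt\to Y$ is trivial because $B$ is contractible. Dividing by $\Gamma_0$ gives $V\cong Y\times\T^r$.
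\end{proof}

\section{Structures of Large Rank}\label{sec:construct}

\subsection{Hypersurfaces transverse to a periodic flow}

On $\R^q$ consider the vector field
\[ X=\sum_{j=1}^q\sin(2\pi x_j)\,\partial_j . \]
Each summand is a projective vector field on the universal cover of the circle, the flow used to build the non-homogeneous $2$-tori of \cite{Gol77,ST83}. The field $X$ is invariant under changes of sign of the coordinates. Its unstable manifolds are the open cells of the unit cubical grid.

Thus $X$ should point out of a neighborhood of any cubical subcomplex. We combine this with a cubical approximation of a hypersurface, in the spirit of \cite{BHV11}, keeping track of the diffeomorphism type.

\begin{proposition}\label{prop:transverse}
Let $M$ be a closed manifold of dimension $m=q-1$, and suppose $TM\oplus\R\cong L_1\oplus\dots\oplus L_q$ for line bundles $L_j$. Let $\epsilon_j\colon\pi_1M\to\{\pm1\}$ be the monodromy of $L_j$. Then there is an immersion $f\colon\widetilde M\to\R^q$, everywhere transverse to $X$, with $f_j(\gamma y)=\epsilon_j(\gamma)f_j(y)$ for all $j$ and $\gamma$.
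\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} Let $W=M\times\R$, let $g\colon W\to\R$ be the projection, and put $Z=M\times[-1,1]$. The Gromov--Phillips theorem \cite{Gro69,Phi70} states that a map from an open manifold to a foliated manifold is homotopic to a map transverse to the foliation, provided it is covered by a bundle epimorphism onto the normal bundle of the foliation. Apply it to the zero section of the flat bundle $\bigoplus L_j\to W$. We obtain a local diffeomorphism $F\colon\widetilde W\to\R^q$ with $F_j\circ\gamma=\epsilon_j(\gamma)F_j$. Its local branches are coordinates on $W$, well defined up to signs.

Choose $\kappa>0$ with $\max_j|\partial_jg|>\kappa$ on $Z$. Choose a smooth odd function $\omega$ that vanishes on $[0,\kappa]$ and is positive on $(\kappa,\infty)$. Then
\[ \xi=\sum_j\omega(\partial_jg)\,\partial_j \]
is a well-defined vector field on $W$, and $\xi g>0$ on $Z$.

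Now keep $\xi$ fixed and multiply $F$ by a large constant. By compactness, each $x\in Z$ is then the center of a coordinate cube $Q_x$ of side $4$ such that:
\begin{enumerate}
\item[(a)] if the component $\xi_j(x)$ is nonzero, then $\partial_jg$ has the sign of $\xi_j(x)$ throughout $Q_x$;
\item[(b)] if $g(x)=\pm1$, then $\pm g>0$ on $Q_x$.
\end{enumerate}
In the new coordinates, $X$ and the lattice $\Z^q$ are well defined on $W$.

\emph{Step 2: a partition of unity.} Let $\varphi$ be the even smooth function vanishing outside $(-1,1)$ with $\varphi(0)=1$ and
\[ \varphi(t)=\bigl(1+e^{1/(1-t)-1/t}\bigr)^{-1}\qquad(0<t<1). \]
It decreases on $[0,1]$, where $\varphi(t)+\varphi(1-t)=1$. So the functions $\lambda_p(x)=\prod_j\varphi(x_j-p_j)$, for $p\in\Z^q$, form a partition of unity.

Put $\psi(t)=\sin(2\pi t)\varphi'(t)/\varphi(t)$ on $(-1,1)$. This function is even and continuous, and
\[ \psi(t)=-\sin(2\pi t)\,(1-\varphi(t))\bigl(t^{-2}+(1-t)^{-2}\bigr)\qquad(0<t<1). \]
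Hence $\psi$ is bounded below and tends to $+\infty$ at $\pm1$.

Where $\lambda_p>0$ we have $X\lambda_p=\lambda_p\sum_j\psi(x_j-p_j)$, and where $\lambda_p=0$ we have $X\lambda_p=0$. If $\lambda_p(x)$ is positive and small, then some $|x_j-p_j|$ is close to $1$. So there is $\delta\in(0,\frac12)$ such that
\begin{equation}\label{eq:lyap}
\lambda_p\le2\delta\quad\Longrightarrow\quad X\lambda_p\ge\lambda_p .
\end{equation}

\emph{Step 3: a staircase function.} Define a smooth function on $Z$ by
\[ v(x)=\sum_{p\in\Z^q\cap Q_x,\ g(p)>0}\lambda_p(x). \]
By (b), $v=0$ on $M\times\{-1\}$ and $v=1$ on $M\times\{1\}$. By \eqref{eq:lyap}, $Xv\ge v$ wherever $v\le2\delta$.

Let $\chi$ be the indicator function of $\{g>0\}$. If $x_j\in[n,n+1]$ with $n\in\Z$, then
\[ \partial_jv(x)=-\varphi'(x_j-n)\sum_{p_j=n}\bigl(\chi(p+e_j)-\chi(p)\bigr)\prod_{i\ne j}\varphi(x_i-p_i). \]
By (a), $\xi_j\,\partial_jv\ge0$ for each $j$. Therefore $\xi v\ge0$.

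\emph{Step 4: the hypersurface.} Choose $\eta>0$ with $\eta<\delta/2$ and $\eta\max_Z|Xg|<\delta/2$. Put $G=v+\eta g$ and $M'=G^{-1}(\delta)$.

Every flow line of $\xi$ in $Z$ runs from $M\times\{-1\}$ to $M\times\{1\}$. Along it, $G$ increases with positive derivative from $-\eta$ to $1+\eta$. So $M'$ is a smooth hypersurface isotopic to $M\times\{-1\}$.

On $M'$ we have $\delta/2\le v\le2\delta$, so $XG\ge v-\eta|Xg|>0$. Thus $M'$ is transverse to $X$, and we take for $f$ the restriction of $F$ to its preimage in $\widetilde W$.
\end{proof}

\subsection{Realizing products}

\begin{proof}[Proof of Theorem \ref{thm:products}(1) and (2)]
(1) Let $f$ be given by Proposition \ref{prop:transverse}. Define $D\colon\widetilde M\times\R^q\times\R\to(\R^2)^q$ by
\begin{equation}\label{eq:dev}
D(y,s,t)=\Bigl(e^{s_j-t}\cos\pi f_j(y),\ e^{s_j+t}\sin\pi f_j(y)\Bigr)_{j=1}^q .
\end{equation}
Translations in $(s,t)$ correspond under $D$ to positive diagonal matrices. An element $\gamma\in\pi_1M$ corresponds to the matrix equal to $\mathrm{diag}(1,\epsilon_j(\gamma))$ on the $j$-th plane.

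We check that $D$ is a local diffeomorphism. By equivariance we may take $(s,t)=0$. The $s$-derivatives span the radial directions of the $q$ planes. In the angular coordinates, the $y$-derivatives span $df(T_y\widetilde M)$, and the $t$-derivative is $(\sin2\pi f_j(y))_j=X_{f(y)}$. By transversality these span $\R^q$. Both sides have dimension $2q$.

Dividing by $\pi_1M\times(\log2)\Z^{q+1}$ gives an affine structure on $M\times\T^{m+2}$ with diagonal holonomy. Restricting \eqref{eq:dev} to $\sum s_j=0$ and projecting to $\Sph^{2q-1}$ gives a projective structure on $M\times\T^{m+1}$ with diagonal holonomy.

(2) If $TM\oplus\R^a$ is a sum of line bundles with $a\ge1$, apply (1) to $M\times\T^{a-1}$. Conversely, for a projective manifold $V$, the bundle $TV\oplus\R$ is isomorphic to the flat bundle defined by the holonomy. If the holonomy is diagonal, this is a sum of line bundles. Take $V=M\times\T^k$ and restrict to $M$.
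\end{proof}

\begin{lemma}\label{lem:exactrank}
If $M$ is a closed stably parallelizable $m$-manifold and $r\ge m+1$, then $M\times\T^r$ has a projective structure of rank $r$ with respect to the diagonal group. It can be chosen affine if $r\ge m+2$.
\end{lemma}

\begin{proof}
The bundle $TM\oplus\R$ is trivial, so we may take all $\epsilon_j$ trivial. For $r=m+1$ use the projective structure above. For $r\ge m+2$ use the product of the affine structure with $r-m-2$ copies of the affine circle $\R_{>0}/\langle2\rangle$.

In each case $\pi_1M$ has trivial holonomy, and $\Z^r$ acts on the universal cover through the lifted action of $N$. So $\Z^r\subset\Gamma_0$. Since $h$ is injective on $\Gamma_0$, we get $\Gamma_0=\Z^r$.
\end{proof}

\section{Lower Bounds for the Rank}\label{sec:lower}

In this section $V$ is as in Theorem \ref{thm:rank}, and $Y$ and $\Lambda$ are as in Proposition \ref{prop:split}. Passing to the finite cover defined by $\Gamma'$, we assume $h(\Gamma)\subset N$. This does not change $\Vt$, $B$ or $\Yt$. Put $c=r+1$. We bound $\dim Y=d-r$ by constructing small open sets.

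\subsection{Small sets from signs}

Let $\sigma\in\{\pm\}^L$. A point of $\Sph^d$ is \emph{$\sigma$-positive} if each of its nonzero blocks has the sign prescribed by $\sigma$. We use the same word for points and orbits in $\Vt$ that develop to such points. Exactly one open orbit $\mathcal O_\sigma\subset\Sph^d$ is $\sigma$-positive, and its closure contains every $\sigma$-positive point.

Let $\widetilde U_\sigma\subset\Vt$ be the union of the orbits whose closures contain a $\sigma$-positive point. It is open by local finiteness, and it is invariant under $B$ and $\Gamma$. So it defines an open set $U_\sigma\subset Y$.

\begin{lemma}\label{lem:small}
Each $U_\sigma$ is small.
\end{lemma}

\begin{proof}
Let $z\in\Vt$ be $\sigma$-positive. Since $\mathcal O_\sigma$ is convex, exactly one open orbit $\Omega(z)$ over $\mathcal O_\sigma$ has $z$ in its closure. Moreover $\Omega(z)$ is locally constant on the set of $\sigma$-positive points.

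Suppose $z$ and $z'$ are $\sigma$-positive points in the closure of the same orbit $F$. The points $D(z)$ and $D(z')$ are not antipodal. The open segment between them lies in a single $\sigma$-positive orbit, whose level in each block is the larger of their two levels. By Lemma \ref{lem:B}(3), $D(\overline F)$ contains the points of the segment near $D(z)$, and hence contains that orbit. So the segment lifts to a path of $\sigma$-positive points from $z$ to $z'$, and $\Omega(z)=\Omega(z')$.

We have thus assigned an open orbit to each $x\in\widetilde U_\sigma$. The assignment is locally constant, because the orbit of any point near $x$ has $x$ in its closure. So a component of $\widetilde U_\sigma$ consists of orbits whose closures meet one fixed $\Ob$. There are finitely many such orbits, and each is relatively compact modulo $B$ by Lemma \ref{lem:B}(2).
\end{proof}

\subsection{General holonomy}

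We use the random choice of sign vectors familiar from the theory of independent families \cite{KS73}.

\begin{proof}[Proof of the first inequality in Theorem \ref{thm:rank}]
The levels of a vertex sum to $c$, so it has at most $c$ nonzero blocks. Hence there are at most $(2d+2)^c$ possibilities for its set of nonzero blocks together with their signs. Each possibility agrees with a uniformly random $\sigma$ with probability at least $2^{-c}$.

Choose $t=\lceil2^cc\log(2d+2)\rceil$ sign vectors independently. The expected number of possibilities agreeing with none of them is at most
\[ (2d+2)^c(1-2^{-c})^t<1 . \]
So for some choice $\sigma_1,\dots,\sigma_t$, every vertex is $\sigma_i$-positive for some $i$. By Lemma \ref{lem:B}(2), the sets $U_{\sigma_i}$ cover $Y$. Lemmas \ref{lem:small} and \ref{lem:lebesgue} give $d-r\le t-1$.
\end{proof}

\subsection{Diagonal holonomy}

Now let $N$ be the diagonal group, and put $n=d+1$. For $a\in\R^n$, let $e^a$ be the positive diagonal matrix with entries $e^{a_i}$. It acts on $\Vt$ and $\Yt$ through its multiple in $N$. Put
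\[ \mathfrak c=\mathfrak b\oplus\R(1,\dots,1)\subset\R^n, \]
a space of dimension $c$, with the maximum norm.

A vertex has exactly $c$ nonzero coordinates. We call their set of indices a \emph{base at $y\in\Yt$} if the vertex lies in the closure of the orbit over $y$. If the signs of $y$ agree with $\sigma$ on some base at $y$, then $y$ lies over $U_\sigma$.

\begin{lemma}\label{lem:bases}
For each $A>0$ there is $R>0$ with the following property. If $S$ and $S'$ are bases at the same point, and $u\in\mathfrak c$ satisfies $u_i\ge-A$ on $S$ and $u_i\le A$ on $S'$, then $\|u\|\le R$.
\end{lemma}

\begin{proof}
There are finitely many pairs $(S,S')$, and the conditions define a polyhedron. So it suffices to show that $u=0$ if $u_i\ge0$ on $S$ and $u_i\le0$ on $S'$.

Let $F$ be the orbit concerned, choose $x\in D(F)$, and write $u=u^+-u^-$ in positive and negative parts. As $t\to\infty$, the points
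\[ x_t=e^{-tu^+}x\qquad\text{and}\qquad e^{tu}x_t=e^{-tu^-}x \]
converge to points whose supports contain $S'$ and $S$ respectively. Both limits lie in $D(\overline F)$ by Lemma \ref{lem:B}(3). Since $B$ acts properly on $\overline F$, the vector $u$ is a multiple of $(1,\dots,1)$. The two inequalities then force $u=0$.
\end{proof}

We shall construct a map $Y\to\mathfrak c^{\,c}$ whose value at $y$ determines a $\sigma$ with $y\in U_\sigma$. The construction corrects the signs in $c$ rounds, each of which secures one more element of a fixed base. This way of counting rounds is borrowed from Clarkson's algorithm for linear programming \cite{Cla95}.

\begin{proof}[Proof of the second inequality in Theorem \ref{thm:rank}]
\emph{Step 1: a cocycle.} Choose a $\Lambda$-equivariant section $s\colon\Yt\to\Vt$. Choose $f\colon\Yt\to\R^n\setminus\{0\}$ representing $D\circ s$, with $f(\gamma y)=h(\gamma)f(y)$ for $\gamma\in\Lambda$. Both exist because the structure groups $B$ and $\R_{>0}$ are contractible.

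The points $e^as(y)$ and $s(e^ay)$ differ by a unique element of $B$. Hence
\[ e^af(y)=e^{\beta(a,y)}f(e^ay) \]
for a continuous map $\beta\colon\R^n\times\Yt\to\mathfrak c$ that is $\Lambda$-invariant in $y$.

Choose a continuous $\theta\colon\Yt\to\R^n$ with $\theta(\gamma y)=\theta(y)+\log h(\gamma)$, and put $g=e^{-\theta}f$. Then $g$ is $\Lambda$-invariant, hence bounded. The $N$-orbits in $\Yt$ are relatively compact and finite in number modulo $\Lambda$. So $\theta(e^ay)-\theta(y)$ is bounded independently of $a$ and $y$. Whenever $g_i(y)\ne0$ we therefore have, uniformly,
\begin{equation}\label{eq:cocycle}
\beta_i(a,y)=a_i+\log|g_i(y)|-\log|g_i(e^ay)|+O(1).
\end{equation}

A base at $y$ is also a base at all nearby points. By compactness of $Y$, there is $\delta>0$ such that every $y$ has a base $S(y)$ on which $|g_i(y)|\ge\delta$. Note that $S(e^ay)$ is also a base at $y$. By \eqref{eq:cocycle}, there is $C>0$ such that for all $a$ and $y$,
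\begin{align}
\beta_i(a,y)&\ge a_i-C\qquad\text{for } i\in S(y),\label{eq:I}\\
\beta_i(a,y)&\le a_i+C\qquad\text{for } i\in S(e^ay).\label{eq:II}
\end{align}
Let $R$ be given by Lemma \ref{lem:bases} for $A=C+3$, and put $T=R+C+3$.

\emph{Step 2: the rounds.} Choose a continuous function $\alpha\colon\R^2\to[0,1]$ such that:
\begin{itemize}
\item $\alpha(x,\mu)=1$ if $x\ge\delta$ and $\mu\ge-C$, or if $x\le-\delta$ and $\mu\le-C-3$;
\item $\alpha(x,\mu)>0$ only if $x>0$ and $\mu>-C-1$, or $x<0$ and $\mu<-C-2$.
\end{itemize}
For $j=1,\dots,c$ define inductively
\begin{align*}
\mu^j_i(y)&=\min\bigl(0,u^1_i(y),\dots,u^{j-1}_i(y)\bigr),\\
a^j_i(y)&=-T\bigl(1-\alpha(g_i(y),\mu_i^j(y))\bigr),\\
u^j(y)&=\beta(a^j(y),y).
\end{align*}
These are continuous $\Lambda$-invariant functions, so they define a map $u=(u^1,\dots,u^c)\colon Y\to\mathfrak c^{\,c}$.

Fix $y_0$, and let $\mathcal N$ be the set of $y$ with $\|u^j(y)-u^j(y_0)\|<\frac12$ for all $j$. We claim that $\mathcal N$ is contained in some $U_\sigma$.

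\emph{Step 3: the case $\|u^j(y_0)\|\le R+1$ for some $j$.} Put $\sigma_i=+$ if $\mu_i^j(y_0)>-C-\frac32$, and $\sigma_i=-$ otherwise. Let $y\in\mathcal N$ and $i\in S(e^{a^j(y)}y)$. By \eqref{eq:II},
\[ a^j_i(y)\ge u^j_i(y)-C>-T, \]
so $\alpha(g_i(y),\mu^j_i(y))>0$. Since $|\mu^j_i(y)-\mu^j_i(y_0)|<\frac12$, the second property of $\alpha$ shows that $g_i(y)$ has sign $\sigma_i$. This holds on a whole base at $y$, so $y\in U_\sigma$.

\emph{Step 4: the remaining case.} Now $\|u^j(y)\|>R$ for all $j$ and all $y\in\mathcal N$. Fix such a $y$, and put $S=S(y)$.

Suppose $i\in S$ and $g_i(y)>0$. Induction on $j$, using \eqref{eq:I}, gives $\mu^j_i\ge-C$, then $a^j_i=0$, and then $u^j_i\ge-C$, for every $j$.

On the other hand, $a^j\le0$, so \eqref{eq:II} gives $u^j_i\le C$ on a base at $y$. By Lemma \ref{lem:bases}, for each $j$ there is $i_j\in S$ with $u^j_{i_j}<-C-3$. By the previous paragraph, $g_{i_j}(y)\le-\delta$. In every later round $j'>j$ we have $\mu^{j'}_{i_j}<-C-3$. This gives $a^{j'}_{i_j}=0$, and so $u^{j'}_{i_j}\ge-C$ by \eqref{eq:I}.

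Therefore $i_1,\dots,i_c$ are distinct, and they exhaust $S$. All coordinates of $y$ in $S$ are negative, so $y\in U_{(-,\dots,-)}$. This proves the claim.

\emph{Step 5: conclusion.} By Lemma \ref{lem:small}, the compact set $u(Y)\subset\R^{c^2}$ is covered by open sets with small preimages. Refine this to a finite cover in which each point lies in at most $c^2+1$ sets, and pull it back to $Y$. Lemma \ref{lem:lebesgue} gives $d-r\le c^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}(3)]
The manifold $M$ is stably parallelizable and aspherical, and $\pi_1M$ has trivial center. A structure with diagonal holonomy on $M\times\T^k$ has rank $r\le k$, by Proposition \ref{prop:split}. Hence
\[ m\le m+k-r\le(r+1)^2\le(k+1)^2. \qedhere \]
\end{proof}

\section{Homotopy Tori}\label{sec:tori}

We first record two facts known in surgery theory, with short proofs.

\begin{lemma}\label{lem:tori}
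Let $Y$ be a homotopy torus of dimension $m$.
\begin{enumerate}
\item $Y$ is stably parallelizable.
\item If $m\ge5$ and $Y\times\T^k$ is diffeomorphic to $\T^{m+k}$, then $Y$ is diffeomorphic to $\T^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The suspension of $Y$ is homotopy equivalent to a wedge of spheres. So the map $J\colon[Y,BO]\to[Y,BG]$, which sends a stable vector bundle to its spherical fibration, is a direct sum of maps $\pi_iBO\to\pi_iBG$. These maps are injective on torsion \cite{Ada66}, so $\ker J$ is torsion-free.

The stable tangent bundle of $Y$ lies in $\ker J$, because its spherical fibration is a homotopy invariant \cite{Ati61}. It is also a torsion element: $Y$ is homeomorphic to $\T^m$, so its rational Pontryagin classes vanish \cite{Nov65}. Hence it is trivial.

(2) By induction we may take $k=1$. Compose the diffeomorphism with a linear automorphism of $\T^{m+1}$ and pass to infinite cyclic covers. This gives $Y\times\R\cong\T^m\times\R$, so $Y$ is $h$-cobordant to $\T^m$. Since $\mathrm{Wh}(\Z^m)=0$, the $s$-cobordism theorem applies.
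\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Proposition \ref{prop:split} with $P$ trivial. In (2), $Y$ is a homotopy torus of dimension $m=d-r$. The two hypotheses read $r\ge m+1$ and $r\ge m+2$. Apply Lemmas \ref{lem:tori}(1) and \ref{lem:exactrank}.
\end{proof}

The next lemma removes the assumption on elliptic elements from questions of existence.

\begin{lemma}\label{lem:elliptic}
If a homotopy torus has a projective structure, then it has one whose holonomy has a finite-index subgroup in a group $N$ without elliptic elements.
\end{lemma}

\begin{proof}
Decompose $\mathbb C^{d+1}$ into the joint generalized eigenspaces of $h(\Z^d)$. On each conjugate pair of non-real eigenspaces, multiply $h$ by a conjugate pair of unitary characters. Choose these close to $1$, and so that all eigenvalues have arguments in $2\pi\mathbb Q$.

The result is a representation in $\SL^\pm(d+1,\R)$ close to $h$. By the Ehresmann--Thurston principle \cite{Gol22}, it is the holonomy of a projective structure on the same smooth manifold. A finite-index subgroup has only positive eigenvalues. Being abelian, that subgroup is conjugate into one of the groups $N$.
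\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
(1) There is a smooth $5$-manifold $Y$ homeomorphic but not diffeomorphic to $\T^5$ \cite{HS70,Wal69,HW69}. For $d\ge12$, the product $Y\times\T^{d-5}$ is affine by Theorem \ref{thm:main}(2). It is not diffeomorphic to $\T^d$, by Lemma \ref{lem:tori}(2).

(2) By Lemma \ref{lem:elliptic} we may assume that the structure has a rank $r$. The first assertion follows from Theorems \ref{thm:main}(1) and \ref{thm:rank}. For $d\ge7$, the first inequality of Theorem \ref{thm:rank} excludes $r=0$, so the manifold has a free smooth circle action. But $\T^d\#\Sigma$ has no effective smooth circle action \cite{AB81}; see also \cite{CWY}. The product with $\T^{d+1}$ is projective by Theorem \ref{thm:main}(2).

(3) By a \emph{finite rational atlas} we mean a finite simplicial complex together with, for each vertex, a simplexwise linear embedding of its closed star onto a neighborhood of the image of that vertex in $\R^{12}$. We require rational vertices and diagonal linear coordinate changes. These conditions can be checked by an algorithm.

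Novikov constructed a computable sequence of triangulated smooth homology $5$-spheres $\Sigma_i$ for which it is undecidable whether $\Sigma_i$ is simply connected, or equivalently a sphere; see \cite{CL06}. They are stably parallelizable, since $\widetilde{KO}(\Sigma_i)\cong\widetilde{KO}(S^5)=0$. So
\[ V_i=(\T^5\#\Sigma_i)\times\T^7 \]
has the affine structure \eqref{eq:dev}, whose holonomy is rational and diagonal.

Cover $V_i$ by finitely many rational polytopes in affine charts, and finely triangulate their common refinement. This shows that $V_i$ has a finite rational atlas. By uniqueness of smooth triangulations, its complex is PL homeomorphic to the given triangulation of $V_i$. We can therefore find such an atlas by enumerating all atlases and all subdivisions.

If $\Sigma_i$ is a sphere, the manifold so found is PL homeomorphic to $\T^{12}$, and we need to know that it is diffeomorphic to $\T^{12}$ for its affine smooth structure. To arrange this, restrict the search to atlases equipped with a piecewise polynomial homeomorphism, with rational coefficients, from a subdivision onto a fixed smooth model of $V_i$, which is a $C^1$ diffeomorphism in the affine charts. Here the model is a real algebraic or piecewise polynomial $C^1$ manifold. Such a model can be computed from a triangulation of the $5$-manifold $\T^5\#\Sigma_i$ by search, since a PL $5$-manifold has a unique smoothing; we then multiply it by the standard $\T^7$. Since $C^1$ diffeomorphisms between compact semialgebraic $C^1$ manifolds can be approximated by semialgebraic ones, we may allow all semialgebraic maps with real algebraic coefficients in this search. The property of being a $C^1$ diffeomorphism is then decidable by Tarski's theorem, and the search terminates with an atlas diffeomorphic to $V_i$.

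Finally, $V_i$ is diffeomorphic to $\T^{12}$ if $\Sigma_i$ is a sphere, and it has non-abelian fundamental group otherwise. An algorithm as in the statement would therefore decide which $\Sigma_i$ are spheres.
\end{proof}

\begin{thebibliography}{BKKT}

\bibitem[AB81]{AB81} A. Assadi and D. Burghelea, Examples of asymmetric differentiable manifolds, \emph{Math. Ann.} 255 (1981), 423--430.

\bibitem[Ada66]{Ada66} J. F. Adams, On the groups $J(X)$, IV, \emph{Topology} 5 (1966), 21--71.

\bibitem[Ati61]{Ati61} M. F. Atiyah, Thom complexes, \emph{Proc. London Math. Soc.} 11 (1961), 291--310.

\bibitem[Ben94]{Ben94} Y. Benoist, Nilvari\'et\'es projectives, \emph{Comment. Math. Helv.} 69 (1994), 447--473.

\bibitem[Ben00]{Ben00} Y. Benoist, Tores affines, \emph{Contemp. Math.} 262 (2000), 1--38.

\bibitem[BHV11]{BHV11} M. Boege, G. Hinojosa and A. Verjovsky, Any smooth knot $S^n\hookrightarrow\R^{n+2}$ is isotopic to a cubic knot contained in the canonical scaffolding of $\R^{n+2}$, \emph{Rev. Mat. Complut.} 24 (2011), 1--13.

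\bibitem[BKKT]{BKKT} M. Bustamante, M. Krannich, A. Kupers and B. Tshishiku, Mapping class groups of exotic tori and actions by $\SL_d(\Z)$, arXiv:2305.08065.

\bibitem[Cho]{Cho} S. Choi, $\mathbb{RP}^n\#\mathbb{RP}^n$ and some others admit no real projective structure, arXiv:2209.02924.

\bibitem[CL06]{CL06} A. V. Chernavsky and V. P. Leksine, Unrecognizability of manifolds, \emph{Ann. Pure Appl. Logic} 141 (2006), 325--335.

\bibitem[Cla95]{Cla95} K. L. Clarkson, Las Vegas algorithms for linear and integer programming when the dimension is small, \emph{J. ACM} 42 (1995), 488--499.

\bibitem[CR72]{CR72} P. E. Conner and F. Raymond, Manifolds with few periodic homeomorphisms, in \emph{Lecture Notes in Math.} 299, Springer, 1972, 1--75.

\bibitem[CWY]{CWY} S. Cappell, S. Weinberger and M. Yan, Closed aspherical manifolds with center, arXiv:1108.2321.

\bibitem[FA75]{FA75} P. M. D. Furness and D. K. Arrowsmith, Locally symmetric spaces, \emph{J. London Math. Soc.} 10 (1975), 487--499.

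\bibitem[FGH81]{FGH81} D. Fried, W. Goldman and M. W. Hirsch, Affine manifolds with nilpotent holonomy, \emph{Comment. Math. Helv.} 56 (1981), 487--523.

\bibitem[Gol77]{Gol77} W. M. Goldman, \emph{Affine manifolds and projective geometry on surfaces}, Senior thesis, Princeton University, 1977.

\bibitem[Gol22]{Gol22} W. M. Goldman, \emph{Geometric Structures on Manifolds}, Grad. Stud. Math. 227, Amer. Math. Soc., 2022.

\bibitem[Gro69]{Gro69} M. Gromov, Stable mappings of foliations into manifolds, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 33 (1969), 707--734.

\bibitem[Gro83]{Gro83} M. Gromov, Filling Riemannian manifolds, \emph{J. Differential Geom.} 18 (1983), 1--147.

\bibitem[HS70]{HS70} W.-C. Hsiang and J. L. Shaneson, Fake tori, in \emph{Topology of Manifolds}, Markham, 1970, 18--51.

\bibitem[HW69]{HW69} W.-C. Hsiang and C. T. C. Wall, On homotopy tori II, \emph{Bull. London Math. Soc.} 1 (1969), 341--342.

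\bibitem[KS73]{KS73} D. J. Kleitman and J. Spencer, Families of $k$-independent sets, \emph{Discrete Math.} 6 (1973), 255--262.

\bibitem[LR26]{LR26} A. Leitner and J. M. Riestenberg, with an appendix by W. de Graaf, Projective structures on $\T^4$ of rank 3 and 4, arXiv:2611.36183.

\bibitem[Nov65]{Nov65} S. P. Novikov, Topological invariance of rational Pontryagin classes, \emph{Dokl. Akad. Nauk SSSR} 163 (1965), 298--300.

\bibitem[NY74]{NY74} T. Nagano and K. Yagi, The affine structures on the real two-torus, I, \emph{Osaka J. Math.} 11 (1974), 181--210.

\bibitem[Phi70]{Phi70} A. Phillips, Smooth maps transverse to a foliation, \emph{Bull. Amer. Math. Soc.} 76 (1970), 792--797.

\bibitem[Smi77]{Smi77} J. Smillie, \emph{Affinely flat manifolds}, Ph.D. thesis, University of Chicago, 1977.

\bibitem[ST83]{ST83} D. Sullivan and W. Thurston, Manifolds with canonical coordinate charts: some examples, \emph{Enseign. Math.} 29 (1983), 15--25.

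\bibitem[Wal69]{Wal69} C. T. C. Wall, On homotopy tori and the annulus theorem, \emph{Bull. London Math. Soc.} 1 (1969), 95--97.

\end{thebibliography}

\end{document}
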